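\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\uu}{{\mathfrak u}}
\newcommand{\ff}{{\mathbf f}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\Ad}{{\rm Ad}}
\begin{document}

\title{Nonvanishing of triple product periods\\ on classical groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for $n$ larger than an absolute constant, and over any number field, the triple product period of any three globally generic cuspidal representations of $SO_{2n+1}$, or of $PGSp_{2n}$, is nonzero. Thus the two obstructions known for $n=1$, a local epsilon factor and a central $L$-value, both disappear in large rank. The same argument shows that every cuspidal representation of $PGL_{2n+1}$, or of $PGL_{2n}$, restricted to this subgroup pairs nontrivially with each of its generic cuspidal representations. This is a Burger--Sarnak principle in which the representation of the subgroup is prescribed globally.
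\end{abstract}

\section{Triple products}

Let $H$ be a split adjoint group over a number field $k$ with ring of adeles $\A$, and put $[H]=H(k)\backslash H(\A)$. Let $\pi_1,\pi_2,\pi_3$ be irreducible cuspidal automorphic representations of $H(\A)$, realised on smooth cusp forms. Their triple product period is the invariant linear form
$$\varphi_1\otimes\varphi_2\otimes\varphi_3\longmapsto\int_{[H]}\varphi_1(h)\varphi_2(h)\varphi_3(h)\,dh .$$

For $H=PGL_2=SO_3$, Prasad proved the following in [P1] and [P2].
\begin{enumerate}
\item {\bf Uniqueness:} at a finite place $v$, the invariant forms on $\pi_{1,v}\otimes\pi_{2,v}\otimes\pi_{3,v}$ make up a space of dimension at most one.
\item {\bf Local obstruction:} this space is nonzero exactly when the triple product epsilon factor at $v$ is $1$.
\item {\bf Burger--Sarnak principle:} given $\pi_1$ and $\pi_2$, the period is nonzero for {\it some} $\pi_3$, which can be chosen to have prescribed supercuspidal components, subject to (2), at finitely many places.
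\end{enumerate}
Which representations $\pi_3$ occur is decided by a theorem of Harris and Kudla [HK], from which the general case of (2) is deduced in [P2].

\begin{theorem}(Harris--Kudla)
For $H=PGL_2$, the triple product period is nonzero if and only if there is a nonzero invariant form at every place and $L(\frac12,\pi_1\otimes\pi_2\otimes\pi_3)\neq0$.
\end{theorem}

The conjectures of [GGP] extend this picture to pairs of groups for which uniqueness holds. For triple products in higher rank uniqueness fails, and the space of local forms can be infinite dimensional, cf.\ [KM], [D]. No Euler product for the period is then expected. The argument for (3), which goes back to [BS], works for any group, but it says nothing about a given $\pi_3$. We have found no result in the literature which decides the nonvanishing for a given general triple in higher rank.

Our purpose is to decide it for the generic spectrum of the two families which begin with $PGL_2$, when the rank is large. A cuspidal representation is called generic if it has a nonzero Whittaker coefficient.

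\begin{theorem}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, and let $H$ be the split group $SO_{2n+1}$ or $PGSp_{2n}$ over a number field. Then the triple product period of any three generic cuspidal representations of $H(\A)$ is nonzero.
\end{theorem}

Nothing is assumed about ramification, temperedness, or the components at infinity. By polarisation, every generic cuspidal representation of such an $H$ contains a form with $\int\varphi^3\neq0$.

Here is the idea of the proof. At an auxiliary large prime we replace the $\varphi_i$ by eigenvectors of a congruence subgroup, of the kind used by Howe and Rodier [Ro]. The resulting cusp forms have a tall narrow peak high in the cusp. For spherical forms of large eigenvalue on $GL_n$, such peaks were found by Brumley and Templier [BT]. We show that in large rank the peaks dominate the period, and that their contribution is an absolutely convergent Euler product with nonzero factors.

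The difficulty is to bound the forms away from the peak, since cusp forms on $H$ are not determined by a Whittaker expansion. Two devices take its place. One is a pointwise estimate (lemma 3) which uses only the boundedness of cusp forms, and which is strong when a certain flag is in good position. The other is a rigid choice of the three eigencharacters (lemma 1), which makes the product of the three forms negligible when the flag is not in good position.

\section{Restriction from $PGL_N$}

The following theorem is proved together with theorem 2.

\begin{theorem}
Let $n\geq n_0$, and let $H\subset PGL_N$ be the split group $SO_{2n+1}$ or $PGSp_{2n}$, with $N=2n+1$ or $2n$. For every cuspidal representation $\Pi$ of $PGL_N(\A)$ and every generic cuspidal representation $\sigma$ of $H(\A)$, there are $\varphi_1\in\Pi$ and $\varphi_2\in\sigma$ with $\int_{[H]}\varphi_1\varphi_2\,dh\neq0$.
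\end{theorem}

Some condition on $\sigma$ is needed: for even $N$ the pairing with the trivial representation is always zero [JR].

We fix notation for both theorems. Assume $n\geq1000$. Let $V$ have basis $e_1,\dots,e_N$ and bilinear form $(e_i,e_j)=(-1)^i\delta_{i+j,N+1}$, and let $V_j$ be the span of $e_1,\dots,e_j$. Then $H$ is the image in $PGL_N$ of the similitude group, and its Lie algebra $\h$ is the fixed algebra of an involution $\theta$ of $\mathfrak{sl}_N$. Put
$$G=H\times H\times H\quad\mbox{(case I)},\qquad G=PGL_N\times H\quad\mbox{(case II)},$$
with $H$ embedded diagonally. We must show that every generic cuspidal representation $\pi$ of $G(\A)$ has nonzero period over $[H]$.

Let $\langle\,,\rangle$ be the sum of the trace forms on $\g$. Let $B=TU$ and $B_H=T_HU_H$ be the upper triangular Borel subgroups of $G$ and $H$; bars denote their opposites. Let $\delta$ and $\delta_H$ be the absolute values of the products of the positive roots. The simple roots of $H$ are $\alpha_j(t)=t_j/t_{j+1}$, $1\leq j\leq n$. A simple root $\alpha$ of $G$ restricts to some $\alpha_{j(\alpha)}$, and at most three have the same restriction. The torus $T_H$ is the subgroup of $T$ on which simple roots with the same $j(\alpha)$ agree.

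On diagonal isometries, $\delta^{1/2}\delta_H^{-1}=\prod_{i\leq n}|t_i|^{c_i}$ with $n-i\leq c_i\leq n-i+\frac32$. Hence on $T_H$
\begin{equation}\label{delta}
\delta^{1/2}\delta_H^{-1}=\prod_{j=1}^n|\alpha_j|^{\sigma_j},\qquad jn/5\leq\sigma_j\leq n^2 .
\end{equation}
For a scalar $z$ we put $\lambda(z)={\rm diag}(z^{N-1},z^{N-3},\dots,z^{1-N})\in T_H$. Every simple root takes the value $z^2$ on it.

\vspace{2mm}
\noindent{\bf Two matrices.} Let $f$ be the shift, $fe_i=e_{i+1}$, $fe_N=0$; it lies in $\h$. Put $\varepsilon=1$ in case I and $\varepsilon=-1$ in case II. Choose $\ell\in[100,104]$ so that neither $\ell$ nor $\ell+1$ is congruent modulo 5 to $0$ or to $N-\ell-2$; this excludes at most four classes. Let $I_0$ be the set of positive $i\equiv1\pmod 5$ with $2i\leq N-\ell-2$, and put
$$I=I_0\cup(N-\ell-I_0),\qquad J=I\cup(I+1).$$
Consecutive elements of $I$ differ by at least 2 and at most 11, and no two elements differ by $\ell$ or $\ell+1$. The set $J\subset[1,N-\ell]$ contains both end points, and meets every block of ten consecutive integers in this interval.

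Choose $m\in[n-5,n-1]$ so that none of $m,m+1,N-m,N+1-m$ is in $I$. This is possible because near $n$ the set $I$ lies in one class modulo 5. With $E_{ij}$ the matrix units, define
$$X=(1+\varepsilon\theta)\sum_{i\in I_0}E_{i,i+\ell+1},\quad f'=(1+\varepsilon\theta)E_{m+1,m},\quad b=[X,f],\quad\eta=b+2f' .$$
Then $X=\sum_{i\in I}\pm E_{i,i+\ell+1}$, and our choices give $X^2=XfX=Xf'=f'X=0$. We have $be_{j+\ell}=\pm e_j$ for $j\in J$, and $b$ kills the other basis vectors. The image of $f'$ is spanned by $e_{m+1}$ and $e_{N+1-m}$, and these two indices are not in $J$. Finally put
$$\begin{array}{llll}
\mbox{I:}&\ff=(f+2f',\,f-2f',\,-2f),&\bu=(1+X,\,1-X,\,1),&\xi=(f+\eta,\,f-\eta,\,-2f),\\
\mbox{II:}&\ff=(f+2f',\,-f),&\bu=(1+X,\,1),&\xi=(f+\eta,\,-f).
\end{array}$$
In both cases $\bu\in[U,U]$, $\xi=\Ad(\bu)\ff$, and $\ff$ and $\xi$ are orthogonal to $\h$. The components of $\xi$ span the same plane as $f$ and $\eta$.

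Fix a nontrivial character $\psi$ of $\A/k$. Then $\psi_U(\exp Y)=\psi(\langle\ff,Y\rangle)$ is a nondegenerate character of $[U]$ which is trivial on $U_H(\A)$. As $G$ is adjoint, $\pi$ is generic for $\psi_U$. We write $W_\varphi$ for the Whittaker coefficient of $\varphi\in\pi$.

\vspace{2mm}
\noindent{\bf Size of Whittaker functions.} We use three known facts. First, over a local field of characteristic zero, the Langlands exponents of a unitary generic representation of $GL_N$, $SO_{2n+1}$ or $Sp_{2n}$ are less than 1 in absolute value [LMT]; the case of $PGSp_{2n}$ follows by restriction. Second, if $\mu$ is the Langlands exponent, a Whittaker function satisfies
$$|W(t\kappa)|\ll\delta^{1/2}(t)\,|t^{-\mu}|\prod_\alpha(1+|\log|\alpha(t)||)^c(1+|\alpha(t)|)^{-A}$$
for some $c$ and all $A$, where $\kappa$ runs over the maximal compact subgroup and $\alpha$ over the simple roots; see [LM] and [W, \S15.2]. Third, at unramified places the formula of [CS] gives $W(t)$ as $\delta^{1/2}(t)$ times a character of the dual group. For almost all places the degree of this character is at most $\prod|\alpha(t)|^{-1}$.

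It follows that on $G(\A)$
\begin{equation}\label{gauge}
|W_\varphi(ut\kappa)|\ll\delta^{1/2}(t)\prod_\alpha|\alpha(t)|^{-2j(\alpha)}\,\Phi(\alpha(t)).
\end{equation}
Here $\Phi(x)$ is $(1+\|x_\infty\|)^{-A}$ times the characteristic function of a compact open subgroup of the finite adeles, and $A$ is arbitrary. The same bound holds over each local field. By (\ref{delta}), $\sigma_j-6j>1$, so
$$\Lambda(W_\varphi)=\int_{U_H(\A)\backslash H(\A)}W_\varphi(h)\,dh$$
converges absolutely, and so do its local analogues.

\vspace{2mm}
\noindent{\bf The test vectors.} Let $\p$ be a prime of $k$ of large norm $q$, with completion $F$, integers $\oo$ and uniformiser $\varpi$. Put $d=\lambda(\varpi)\in H(F)$. For a group $L$ over $\oo$, let $L(\p)$ be the kernel of $L(\oo)\to L(\Fq)$. An element $\zeta\in\g(\Fq)$ defines the character $\chi_\zeta(1+\varpi Y)=\psi(\varpi^{-1}\langle\zeta,Y\rangle)$ of $G(\p)$. Let $E_\zeta$ be the projector onto its eigenspace, and let $R$ denote right translation. For $\varphi\in\pi$ put
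$$\varphi_\p=R(\bu)E_{\ff}R(d)\varphi\in\pi ,$$
with $\bu$ placed at $\p$. This form transforms under $G(\p)$ by $\chi_\xi$, so it is fixed by $H(\p)$.

We give $[U_H]$ volume one, and likewise $H(\oo)$ and $U_H(\oo)$ for almost all $\p$. The image of $d^{-1}H(\p)$ in $U_H(F)\backslash H(F)$ then has volume
$$c_\p=\delta_H(d)\,q^{n^2}/|H(\Fq)| .$$

\begin{theorem}
Let $n\geq n_0$. For every $\varphi\in\pi$,
$$\lim_{q\to\infty}\;c_\p^{-1}\int_{[H]}\varphi_\p(h)\,dh=\Lambda(W_\varphi).$$
\end{theorem}

\begin{theorem}
Let $n\geq1000$, and let $F$ be any local field of characteristic zero. On the $\psi_U$-Whittaker model of any irreducible unitary generic representation of $G(F)$, the $H(F)$-invariant form $W\mapsto\int_{U_H(F)\backslash H(F)}W(h)\,dh$ is nonzero.
\end{theorem}

\noindent{\bf Proof of theorems 2 and 3 :} For factorisable $\varphi$, $\Lambda(W_\varphi)$ is an absolutely convergent Euler product. The product of the unramified factors outside a large finite set of places is therefore nonzero. By theorem 5, we can choose $\varphi$ so that the remaining factors are nonzero too. By theorem 4, the period of $\varphi_\p$ is then nonzero for all but finitely many $\p$.

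\vspace{3mm}
Theorem 4 is proved in section 5, and theorem 5 in section 6.

\section{Rigidity}

\begin{lemma}
The following hold over any field of characteristic not 2.

(a) Let $300\leq r\leq n/2$. If $V'\subset V$ has dimension $r$ and $\dim(V'+fV'+\eta V')\leq r+1$, then $V'=V_r$.

(b) Let $V'_{r_1}\subset\dots\subset V'_{r_2}$ satisfy $\dim V'_j=j$ and $fV'_j+\eta V'_j\subset V'_{j+1}$. If $[r_1,r_2)$ contains an integer of $[300,n/2]$, then $V'_j=V_j$ for all $j$.

(c) If $Z$ is lower triangular, and $[Z,f]$ and $[Z,\eta]$ are upper triangular, then $Z$ is a scalar.
\end{lemma}

\noindent{\bf Proof :} (a) The subspace $V'$ satisfies
$$\dim(V'+fV')\leq r+1,\qquad\dim(V'+fV'+bV'+f'V)\leq r+3 .$$
These conditions define a closed subvariety of the Grassmannian which is stable under $\lambda({\mathbb G}_m)$. A point which is not fixed has two distinct limits. So it is enough to show that the only fixed point is $V_r$.

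A fixed point is spanned by the $e_j$ with $j$ in a set $\Sigma$ of size $r$. The first condition says that $\Sigma=\Sigma_1\cup\Sigma_2$, with $\Sigma_1=(a,a']$ and $\Sigma_2=(c,N]$ disjoint intervals, possibly empty. Call $j\in J$ an {\it exit} if $j\notin\Sigma$ and $j+\ell\in\Sigma$. By the second condition there are at most three exits.

Suppose $|\Sigma_2|\geq\ell$. The interval $(c-\ell,c]$ contains ten disjoint blocks of length ten, each with an element of $J$. At least seven of these elements are not exits, and so lie in $\Sigma_1$. Hence $|\Sigma_1|\geq40$ and $a\geq\ell$. If instead $|\Sigma_2|<\ell$, then $|\Sigma_1|>\ell$. Thus $|\Sigma_1|\geq40$ in either case. If $a\geq\ell$, the interval $(a-\ell,a-\ell+40]$ contains four exits, which is impossible. Therefore $a<\ell$, $|\Sigma_2|<\ell$ and $|\Sigma_1|>\ell$.

Now $a'+1$, $m+1$ and $N+1-m$ are distinct and lie outside $\Sigma$. By the second condition, the only possible exit is $a'+1$. If $a\geq1$, the largest $j\in J$ with $j\leq a$ is an exit. If $\Sigma_2$ is nonempty, $N-\ell$ is an exit. Neither equals $a'+1$, so $\Sigma=[1,r]$.

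(b) By (a), $V'_j=V_j$ for one value of $j$. This propagates, since $V_j+fV_j=V_{j+1}$ and $V_j\cap f^{-1}V_j=V_{j-1}$ for $0<j<N$.

(c) As $[Z,f]$ is also strictly lower triangular, it is zero, so $Z=\sum s_rf^r$. Let $\ell<r<N$. Choose $i\in J\cap(r-\ell,r]$ and put $j=i+\ell-r$, so that $1\leq j\leq\ell$ and $j<i$. Then $\eta e_j=0$, and the $(i,j)$ entry of $[Z,\eta]$ is $\pm s_r$. Hence $s_r=0$. It follows that $[Z,b]$ is upper triangular, and therefore $[Z,f']=0$. For $1\leq r\leq\ell$, the $(m+1,m-r)$ entry of $[Z,f']$ is $-s_r$. This proves (c).

\section{Bounds for the test vectors}

In this section and the next, $\varphi$ is fixed, and we may assume that it is a product of cusp forms on the factors of $G$. It is bounded, together with all its derivatives. We take $q$ so large that $\p\nmid6N$, and $\psi$ and $\varphi$ are unramified at $\p$. Implied constants may depend on $k$, $n$ and $\varphi$, but not on $\p$. The letter $C$ denotes {\it absolute} constants. A quantity is {\it negligible} if it is $O(q^{-A})$ for every $A$.

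Let ${\cal A}$ be the group of positive real diagonal isometries, embedded diagonally at the infinite places. Absolute values are idelic; thus $|\beta(a)|=\beta(a)^{[k:{\mathbb Q}]}$ for a root $\beta$, and $|\alpha_j(d)|=q^{-2}$. A {\it Siegel point} is an element
$$g=a\omega\kappa,\qquad a\in{\cal A},\quad|\alpha_j(a)|\gg1,\quad\kappa\in G(\oo),$$
where $\omega$ lies in a fixed compact subset of $G(\A)$ and has trivial component at $\p$.

The first two lemmas concern one factor $G_1$ of $G$, and we use the above notation for $G_1$. Let $P$ be the stabiliser of the vector $e_1$ in $SO(V)$, $Sp(V)$ or $SL(V)$, according to the type of $G_1$. Its Levi factor $G'$ is the group of the same type on $V^\flat$, the span of $e_2,\dots,e_{N-1}$ (of $e_2,\dots,e_N$ for $SL$). Let $\bar B'$ be the lower triangular Borel subgroup of $G'$. Call $\zeta\in\g_1(\Fq)$ {\it regular} if it is strictly lower triangular with nonzero subdiagonal entries.

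\begin{lemma}
Let $\zeta$ be regular, and let $y\in\bar B'(F)$ satisfy $\chi_\zeta(x)=\chi_\zeta(y^{-1}xy)$ for all $x\in P(\p)\cap yP(\p)y^{-1}$. Then $y\in\bar B'(\p)$.
\end{lemma}

\noindent{\bf Proof :} We use induction on $\dim V$; there is nothing to prove when $G'$ is trivial. Let $L$ be the standard lattice of $V^\flat$, and let $w_0\in L$ lift the $V^\flat$-component of $\zeta e_1$. Its $e_2$-coordinate is a unit. Apply the hypothesis to the elements of the unipotent radical of $P$ whose first row is given by a linear form $\mu$ on $V^\flat$. It gives $\mu(w_0-yw_0)\in\p^2$ whenever $\mu(L+yL)\subset\p$. Hence $w_0-yw_0\in\varpi(L+yL)$. That is, $yw=w'$ for some $w,w'\in w_0+\varpi L$.

By scaling the first coordinate and clearing the later ones, we can write $w=y_1w_1$ and $w'=y_2w_1$, with $y_1,y_2\in\bar B'(\oo)$ congruent modulo $\p$. Here $w_1=e_2$ for $Sp$ and $SL$. For $SO$ we have $w_1=e_2+ce_{N-1}$, with $c$ determined by $(w,w)=(w',w')$.

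The element $y'=y_2^{-1}yy_1\in\bar B'(F)$ fixes $w_1$. In the orthogonal case it preserves the line of $e_{N-1}$ and the nonzero number $(w_1,e_{N-1})$, so it fixes $e_{N-1}$. Thus $y'$ fixes $e_2$ in all cases. It satisfies the hypothesis for $y_1^{-1}\zeta y_1$, whose block on $V^\flat$ is regular. The induction hypothesis, applied to the stabiliser of $e_2$ in $G'$, gives $y'\equiv1\pmod\p$. Hence $y\equiv1\pmod\p$.

\vspace{3mm}
Call an index $i$ {\it good} for $\kappa\in G_1(\oo)$ if the $(1,i)$ entry of $\kappa^{-1}$ is a unit, and $i\neq n+1$ in the orthogonal case. A good index exists, because in the orthogonal case the first row of $\kappa^{-1}$ is isotropic. Put $\varrho=N-2$ in the orthogonal case, and $\varrho=N$ otherwise.

\begin{lemma}
Let $\varphi_1$ be a cusp form on $G_1$, let $f_1$ be the component of $\ff$ on this factor, and let $\phi=E_{f_1}R(d)\varphi_1$. If $a\omega\kappa$ is a Siegel point and $i$ is good for $\kappa$, then
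$$|\phi(a\omega\kappa)|^2\ll\delta(ad)\,|a_id_1|^{-\varrho}\prod_{\beta>0}\max\Bigl(1,\frac q{|\beta(a)|}\Bigr).$$
\end{lemma}

\noindent{\bf Proof :} Let $w\in G_1(k)$ be a signed permutation matrix with $we_i=\pm e_1$. Then $w\,a\omega\kappa=a'\omega'\kappa'$, with $a'=waw^{-1}$, $\omega'$ bounded and $\kappa'=w\kappa$. The first coordinate of $\kappa'^{-1}e_1$ is a unit, so $\kappa'=p_0y_0$ with $p_0\in P(\oo)$ and $y_0\in\bar B(\oo)$. Since $d^{-1}\bar B(\oo)d\subset G_1(\oo)$, the group $\bar B(\oo)$ fixes $R(d)\varphi_1$. Hence
$$R(y_0)\phi=E_\zeta R(d)\varphi_1,\qquad\zeta=\Ad(y_0)f_1,$$
and $\zeta$ is regular. The character $\chi_\zeta$ is trivial on $\bar B(\p)$. So in this formula $E_\zeta$ may be replaced by the projector $E$ attached to the restriction of $\chi_\zeta$ to $P(\p)$.

The space $[P]$ has finite volume, so $v(p)=\varphi_1(p\,a'\omega'd)$ has norm $O(1)$ in $L^2([P])$. It is fixed by the compact group ${\cal B}=d\bar B'(\oo)d^{-1}$, which contains $\bar B'(\p)$. By lemma 2, $ER(y)E=0$ for $y\in{\cal B}$ outside $\bar B'(\p)$. The vectors $R(y)Ev$, $y\in{\cal B}/\bar B'(\p)$, are therefore orthogonal, and each has inner product $\|Ev\|^2$ with $v$. Bessel's inequality gives
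\begin{equation}\label{bessel}
\int_{[P]}|\phi(p\,a'\omega'\kappa')|^2dp=\|Ev\|^2\ll[{\cal B}:\bar B'(\p)]^{-1}\asymp q^{-\dim\bar B'}\,\delta(d)\,|d_1|^{-\varrho}.
\end{equation}
The same bound holds for the Archimedean derivatives of $\phi$.

Let ${\cal U}\subset P(\A)$ be the product of $P(\p)$ and a fixed small neighbourhood of the identity away from $\p$. On ${\cal U}$, the function $x\mapsto|\phi(a'x\omega'\kappa')|$ depends only on $x_\infty$. By Sobolev's inequality, $|\phi(a'\omega'\kappa')|^2$ is bounded by the mean squares of finitely many derivatives of $\phi$ at the points $p\,a'\omega'\kappa'$, $p\in a'{\cal U}a'^{-1}$. This set of $p$ has volume $\asymp q^{-\dim P}|a_i|^\varrho$.

The fibres of its projection to $[P]$ are bounded by the number of $\gamma\in P(k)\cap a'{\cal U}{\cal U}^{-1}a'^{-1}$. The $(r,s)$ entry of $w^{-1}\gamma w-1$ lies in $\p$ times a fixed fractional ideal, and is $O(a_r/a_s)$ at each infinite place. It therefore vanishes for $r\geq s$, and takes $O(1+|a_r/a_s|/q)$ values for $r<s$. So the fibres have size
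$$\ll\prod_{\beta>0}\max(1,|\beta(a)|/q)=\delta(a)\,q^{-\dim U}\prod_{\beta>0}\max(1,q/|\beta(a)|).$$
Multiply (\ref{bessel}) by this and divide by the volume. As $\dim P=\dim U+\dim\bar B'$, the lemma follows.

\vspace{3mm}
We return to $G$. Fix $\epsilon=n^{-3}$. Given $a$, call a positive root $\beta$ {\it contracted} if $|\beta(a)|\geq q^{2+\epsilon}$. Let $X_\beta$ be a root vector, and $x_\beta(y)=\exp(yX_\beta)$.

\begin{lemma}
Let $g=a\omega\kappa$ be a Siegel point.

(a) If $U'\subset U$ is generated by contracted root groups, then $\varphi_\p(g)-\int_{[U']}\varphi_\p(ug)\,du$ is negligible.

(b) For each $\beta>0$ there is a set $\Sigma_\beta(a)\subset\Fq$ of size $O(1+q^{2+\epsilon}/|\beta(a)|)$, equal to $\{0\}$ if $\beta$ is contracted, such that $\varphi_\p(g)$ is negligible unless $\langle\Ad(\kappa)\xi,X_\beta\rangle$ lies in $\Sigma_\beta(a)$ modulo $\p$.
\end{lemma}

\noindent{\bf Proof :} Expand $y\mapsto\varphi_\p(x_\beta(y)g)$ in the characters $\psi(\mu y)$, $\mu\in k$. The frequencies lie in ${\mathfrak c}\p^{-2}$, for a fixed fractional ideal ${\mathfrak c}$. By the transformation law under $G(\p)$, they satisfy $\varpi^2\mu\equiv\langle\Ad(\kappa)\xi,X_\beta\rangle\pmod\p$. The Archimedean derivatives of $\varphi_\p$ are bounded independently of $\p$, so the coefficients are $O((1+\|\beta(a)\mu\|)^{-A})$. Here $\|\cdot\|$ is the maximum over the infinite places.

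Call $\mu$ {\it small} if $\|\beta(a)\mu\|^{[k:{\mathbb Q}]}\leq q^{\epsilon/2}$. The other frequencies have negligible sum. There are $O(1+q^{2+\epsilon}/|\beta(a)|)$ small elements in ${\mathfrak c}\p^{-2}$. If $\beta$ is contracted only $0$ is small, by the product formula. This proves (b), and proves (a) for one root group.

For $y$ in a fixed compact fundamental domain of $\A/k$, $x_\beta(y)g$ is again a Siegel point with the same $a$. So (a) follows by treating the root groups one at a time.

\section{The limit formula}

\noindent{\bf Proof of theorem 4 :} Let ${\cal R}$ be the set of $h\in H(\A)$ whose Iwasawa component $t\in T_H(\A)$ satisfies $|\alpha_j(t)|\geq q^{3/2}$ for all $j$. By reduction theory, $B_H(k)\backslash{\cal R}$ embeds in $[H]$ for large $q$. Moreover $B_H(k)\backslash{\cal R}$, and the complement of its image, are covered by Siegel points $a\omega\kappa$ of $H$. The measure on these is $\delta_H(a)^{-1}da\,d\kappa$ times a measure of bounded mass in $\omega$. Since $[H]$ has finite volume, negligible errors can be ignored.

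For a Siegel point write
$$|a_j/a_{j+1}|=q^{2-2x_j}\quad(1\leq j<N),\qquad S=\sum_{j=1}^nj\,x_j^+,$$
where $x^+=\max(x,0)$. Then $x_{N-j}=x_j\leq2$ and $|\alpha_j(ad)|=q^{-2x_j}$. The number $S$ measures how far the point lies below the peak, and $S\geq\frac14$ outside ${\cal R}$.

Let ${\cal K}(a)\subset H(\Fq)$ be the set of classes of $\kappa$ which satisfy all the conditions of lemma 4(b). For such $\kappa$, the matrices $\kappa f\kappa^{-1}$ and $\kappa\eta\kappa^{-1}$ vanish modulo $\p$ at each position $(i',i)$ with $|a_i/a_{i'}|\geq q^{2+\epsilon}$. Call $j$ {\it high} if $x_j\leq\frac13$. The vanishing holds whenever $[i,i')$ contains two high indices. In particular, with $V'_j=\kappa^{-1}V_j$ modulo $\p$,
\begin{equation}\label{hess}
fV'_j+\eta V'_j\subset V'_{j+1}\quad\mbox{if $j$ and $j+1$ are high.}
\end{equation}

We first show that the complement of ${\cal R}$ contributes $o(c_\p)$. If some $x_j<-\epsilon$, all roots in the unipotent radical of a proper parabolic subgroup are contracted. Then $\varphi_\p$ is negligible, by lemma 4(a) and cuspidality. So assume that all $x_j\geq-\epsilon$. These $a$ have measure $O((\log q)^n)$, and it is enough to prove
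\begin{equation}\label{goal}
\delta_H(ad)^{-1}\,q^{-n^2}\,|{\cal K}(a)|\,|\varphi_\p(a\omega\kappa)|\ll q^{-1}\qquad\mbox{for }\kappa\in{\cal K}(a),\ S\geq\tfrac14 .
\end{equation}
The saving comes from (\ref{delta}), which gives
\begin{equation}\label{save}
\delta^{1/2}(ad)\,\delta_H(ad)^{-1}\leq q^{\,2-2nS/5}.
\end{equation}
Steps 1 and 2 below prove (\ref{goal}), and step 3 evaluates the integral over ${\cal R}$.

\begin{enumerate}
\item {\it Far below the peak.} Let $s$ be the number of $j\leq n$ which are not high. Then $S\geq s(s+1)/6$. Also $\sum_{j\leq n}x_j^+\leq2r+S/r$ for every integer $r\geq1$. Hence both $s$ and $\sum x_j^+$ are at most $C(1+\sqrt S)$.

An interval $[i,i')$ of length at least $2s+2$ contains two high indices. So there are at most $D=N(2s+1)$ pairs $i<i'$ with $|a_i/a_{i'}|<q^{2+\epsilon}$. For $\kappa\in{\cal K}(a)$, the matrix $\kappa f\kappa^{-1}$ thus lies in a subspace of $\h(\Fq)$ of dimension at most $n^2+n+D$. The centraliser of $f$ in $H(\Fq)$ has order $q^n$, and so
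$$|{\cal K}(a)|\leq q^{\,n^2+2n+D}.$$

We apply lemma 3 on each factor of $G$, to the corresponding component of $\kappa\bu$. We claim that there is a good index $i\leq C(1+s)$. If $300+2s>n/2$, any good index will do. Otherwise there is an $r\in[300,300+2s]$ with $r$ and $r+1$ high. By (\ref{hess}) and lemma 1(a), $\kappa$ preserves $V_r$ modulo $\p$, and so does $\bu$. As $e_1\in V_r$, some $i\leq r$ is good. This proves the claim.

For this $i$ we have $|a_id_1|^{-1}\leq q^{3i+2\sum x_j^+}$, and the product in lemma 3 is $O(q^D)$. Therefore
$$|\varphi_\p(a\omega\kappa)|\ll\delta^{1/2}(ad)\,q^{Cn(1+\sqrt S)}.$$
By (\ref{save}), the left side of (\ref{goal}) is $O(q^{\,Cn(1+\sqrt S)-2nS/5})$. This proves (\ref{goal}) when $S\geq S_0$, for an absolute constant $S_0$.

\item {\it Near the peak.} Let $\frac14\leq S\leq S_0$, and fix an absolute integer $r\geq\max(300,3S_0)$. Assume $n\geq2r$. All $j\in[r,N-r]$ are high. By (\ref{hess}) and lemma 1(b), $\kappa$ lies modulo $\p$ in the parabolic subgroup $Q=MU_Q$ of $G$ which stabilises $V_r\subset\dots\subset V_{N-r}$ on each factor.

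For $r<j\leq n$, the $(j+1,j)$ entry of $\kappa f\kappa^{-1}$ is $\kappa_{j+1,j+1}/\kappa_{jj}$. By lemma 4(b) it takes $O(q^{2x_j^++\epsilon})$ values. Hence
$$|{\cal K}(a)|\ll q^{\,n^2+r^2+2S_0+1}\leq q^{\,n^2+C}.$$

The group $M$ is the product of three copies of $GL_r$ and a torus whose coordinates are the simple roots with $j(\alpha)>r$. It acts on $U_Q/[U_Q,U_Q]$ by the three standard representations and these roots. All roots of $[U_Q,U_Q]$ are contracted. By lemma 4(a), cuspidality, and the Fourier expansion of Piatetski-Shapiro and Shalika [Sh] on each $GL_r$,
\begin{equation}\label{exp}
\varphi_\p(g)=\sum_{\gamma\in(U\cap M)(k)\backslash M(k)}W_{\varphi_\p}(\gamma g)+\mbox{negligible}.
\end{equation}

Now $W_{\varphi_\p}(\gamma g)$ is a twisted average of $W_\varphi(\gamma g\bu yd)$ over $y\in G(\p)$, and $\kappa\bu yd\in Q(\oo)\,d\,G(\oo)$. So the Iwasawa component in $M(\A)$ of $g\bu yd$ has the form $z=a\omega_M\kappa_Md$, with $\omega_M$ bounded and $\kappa_M\in M(\oo)$.

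Insert (\ref{gauge}), and sum first over $T(k)$, using $\sum_{\mu\in k^*}\Phi(\mu x)\ll|x|^{-c}$. This holds for any fixed $c\geq1$ once $A$ is large. The sum in (\ref{exp}) is then bounded by the supremum, over such $z$, of
$$\sum_{\gamma\in(B\cap M)(k)\backslash M(k)}\Bigl(\delta^{1/2}\prod_\alpha|\alpha|^{-\nu_{j(\alpha)}}\Bigr)(\gamma z),$$
where we may take $\nu_j=3j^2$ for $j\leq r$, and $\nu_j=3j$ for $j>r$. This equals
$$\delta_Q^{1/2}(z)\prod_{j(\alpha)>r}|\alpha(z)|^{-3j(\alpha)}$$
times a product of three Eisenstein series on $GL_r$, whose parameters depend only on $r$. They converge absolutely, since the inducing character pairs to $7>2$ with each simple coroot. They have moderate growth, with an exponent depending only on $r$, and are evaluated at points of adelic height $O(q^C)$.

Finally $\delta_Q^{1/2}(z)\ll\delta^{1/2}(ad)q^C$, and the product over $\alpha$ is $O(q^{18S_0})$. Thus
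$$|\varphi_\p(g)|\ll\delta^{1/2}(ad)\,q^C .$$
By (\ref{save}), the left side of (\ref{goal}) is $O(q^{\,C-n/10})$. This proves (\ref{goal}) for $n\geq n_0$, with $n_0$ absolute.

\item {\it The peak.} On ${\cal R}$ every index is high and every nonsimple root is contracted. By lemma 1(b), $\varphi_\p$ is negligible on ${\cal R}$ outside
$${\cal R}'=\{h\in{\cal R}:h_\p\in B_H(F)H(\p)\}.$$
By lemma 4(a), it equals $\sum_{\gamma\in T(k)}W_{\varphi_\p}(\gamma h)$ up to a negligible error.

Write $W_\varphi=W^\p W^\circ$, with $W^\circ$ the spherical Whittaker function at $\p$ and $W^\circ(1)=1$. Then $W_{\varphi_\p}=W^\p W'$. As $\bar B(\p)$ fixes $R(d)W^\circ$ and $\bu\in[U,U]$, we have for $t\in T(F)$
$$W'(t)=\frac{W^\circ(td)}{{\rm vol}\,U(\p)}\int_{U(\p)}\psi_U(txt^{-1})\,\overline{\chi_\ff(x)}\,dx
=\left\{\begin{array}{ll}1&\mbox{if }td\in T(\p),\\0&\mbox{otherwise.}\end{array}\right.$$
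In particular, on $B_H(F)H(\p)$ the function $W'$ is the characteristic function of $U_H(F)d^{-1}H(\p)$.

Let $h=a\omega\kappa\in{\cal R}'$, and suppose $W_{\varphi_\p}(\gamma h)\neq0$. Then $\alpha(\gamma)\in{\mathfrak c}\p^{-2}$ for each simple root $\alpha$, with ${\mathfrak c}$ fixed. Moreover $\alpha(\gamma)-\alpha'(\gamma)\in{\mathfrak c}\p^{-1}$ whenever $j(\alpha)=j(\alpha')$. By (\ref{gauge}) we may discard those $\gamma$ for which some $\alpha(\gamma)$ is not small, in the sense of the proof of lemma 4. For the others, $\alpha(\gamma)-\alpha'(\gamma)$ has norm $O(q^{\epsilon-3/2})$, and so is zero. Thus only $\gamma\in T_H(k)$ remain.

Since $\psi_U$ is trivial on $U_H(\A)$, the integral over $B_H(k)\backslash{\cal R}'$ now unfolds to
$$\int_{U_H(\A)\backslash{\cal R}'}W_{\varphi_\p}(h)\,dh=c_\p\int W_\varphi(h)\,dh .$$
The last integral is over those $h\in U_H(\A)\backslash H(\A)$ with $h_\p\in U_H(F)H(\oo)$ and $|\alpha_j(t)|\geq q^{-1/2}$ for all $j$. Any given $h$ satisfies these conditions for large $q$. By dominated convergence the integral tends to $\Lambda(W_\varphi)$, and theorem 4 is proved.
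\end{enumerate}

\section{Local case}

We now work over a fixed local field $F$, Archimedean or not, and write $G$ for $G(F)$, and so on. The test vectors are replaced by microlocalised vectors, in the spirit of [NV].

\vspace{2mm}
\noindent{\bf Proof of theorem 5 :} Fix a Whittaker function $W$ with $W(1)=1$. It is bounded, by (\ref{gauge}). Let $\rho\in C_c^\infty(\g)$. For small $z\in F^*$ put $d=\lambda(z)$ and
$$W_z(g)=\int_\g\rho(Y)\,\psi(-z^{-1}\langle\ff,Y\rangle)\,W(g\,\bu\,e^{zY}d)\,dY .$$
This lies in the Whittaker model. We find the asymptotics of $\int_{U_H\backslash H}W_z$ as $z\to0$.

For $t\in T$ and $\kappa$ in a compact subset of $G$, let $\Delta(t,\kappa)$ be the norm in $\g/\bb$ of $\Ad(\kappa)\xi-\Ad(t^{-1})\ff$. We claim that for every $A$
\begin{equation}\label{nonstat}
|W_z(d^{-1}t\kappa)|\ll\bigl(1+\Delta(t,\kappa)/|z|\bigr)^{-A}\sup_Y|W(d^{-1}t\kappa\bu e^{zY}d)|,
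\end{equation}
with $Y$ in a fixed compact set. Indeed, for $X_1\in\uu$,
$$W_z(d^{-1}t\kappa)=\psi(-z^{-1}\langle\Ad(t^{-1})\ff,X_1\rangle)\,W_z(d^{-1}te^{zX_1}\kappa).$$
Average this against a fixed test function of $X_1$, and change variables by $e^{zX_1}\kappa\bu e^{zY}=\kappa\bu e^{zY'}$. Then $Y$ equals $Y'-\Ad(\kappa\bu)^{-1}X_1$ plus $z$ times an analytic function of all the variables. For fixed $Y'$, the integral over $X_1$ is the Fourier transform, at $z^{-1}(\Ad(\kappa)\xi-\Ad(t^{-1})\ff)$, of a function in a bounded subset of $C_c^\infty(\uu)$. This proves (\ref{nonstat}).

Let ${\cal N}$ be a small neighbourhood of $0$ in $\bar\bb_H$. Take $t\in T_H$, and $\kappa$ in the maximal compact subgroup of $H$. We show that $\Delta(t,\kappa)$ is bounded below when $t\kappa\notin U_H\exp{\cal N}$. Suppose $\Delta(t_i,\kappa_i)\to0$ and $\kappa_i\to\kappa$. Then $\Ad(\kappa)\xi$ vanishes below the subdiagonal, so $\kappa\in B_H$ by lemma 1(b). Comparing subdiagonals, we see that $t_i\kappa_i$ converges to an element of $U_H$, which proves the assertion.

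By (\ref{delta}) and (\ref{gauge}), the supremum in (\ref{nonstat}) has integral $O(|z|^{-c})$ over $U_H\backslash H$, for some $c$. Hence the complement of $U_Hd^{-1}\exp{\cal N}$ contributes $O(|z|^A)$ for every $A$.

On the remaining set write $h=d^{-1}e^{zZ}$, with $zZ\in{\cal N}$. By lemma 1(c), the map $Z\mapsto[Z,\xi]$ from $\bar\bb_H$ to $\g/\bb$ is injective. So (\ref{nonstat}) gives $|W_z(d^{-1}e^{zZ})|\ll(1+\|Z\|)^{-A}$, and we may pass to the limit pointwise in $Z$.

Put $Z'=\Ad(\bu^{-1})Z$, so that $\langle\ff,Z'\rangle=\langle\xi,Z\rangle=0$. Let the subscripts $\pm$ denote components in $\g=\uu\oplus\bar\bb$. The alternating form $\Omega(Y_1,Y_2)=\langle\ff,[Y_1,Y_2]\rangle$ vanishes on both summands. Write $e^{zZ'}e^{zY}=e^{zY_1}e^{zY_2}$, with $Y_1\in\uu$ and $Y_2\in\bar\bb$. Since $\bu\in[U,U]$,
$$W(d^{-1}e^{zZ}\bu e^{zY}d)=\psi(z^{-1}\langle\ff,Y_1\rangle)\,W(d^{-1}e^{zY_2}d),$$
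and the last factor tends to 1. The Campbell--Hausdorff formula gives
$$z^{-1}\langle\ff,Y_1-Y\rangle\longrightarrow\Omega(Z',Y_+)-\tfrac12\Omega(Z'_+,Z'_-)-\tfrac12\Omega(Y_+,Y_-).$$

Choose $\rho(Y)=\rho_+(Y_+)\rho_-(Y_-)\psi(\frac12\Omega(Y_+,Y_-))$, with $\int\rho_-=1$. Then $\delta_H(d)^{-1}|z|^{-\dim B_H}\int_{U_H\backslash H}W_z$ tends to a positive multiple of
$$\int_{\bar\bb_H}\psi\bigl(-\tfrac12\Omega(Z'_+,Z'_-)\bigr)\,\widehat{\rho_+}([\ff,Z'])\,dZ ,$$
where $\widehat{\rho_+}$ is the Fourier transform, a function on $\uu^*=\g/\bb$. The map $Z\mapsto[\ff,Z']=\Ad(\bu^{-1})[\xi,Z]$ into $\g/\bb$ is injective. The last integral is thus the value on $\widehat{\rho_+}$ of a nonzero tempered measure. It is nonzero for some $\rho_+\in C_c^\infty(\uu)$, and this proves the theorem.

\vspace{3mm}
\noindent{\bf Remark :} In case I, theorem 5 says that any three unitary generic representations of $H(F)$ carry an invariant trilinear form. This includes three discrete series representations, which for $PGL_2$ is precisely the case in which the epsilon factor can be $-1$.

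\section{Epilogue}

The proof rests on the fact that the exponents $\sigma_j$ in (\ref{delta}) grow with the rank. For the pairs of [GGP] there is no such margin, as there cannot be, since their periods vanish with a central $L$-value. Accordingly the method says nothing about the questions on nonvanishing of $L(\frac12,\Pi\times\Pi')$ raised at the end of [P2]. The constant $n_0$ is effective but large, and we have not tried to optimise it. The following questions are left open.

\vspace{2mm}
\noindent{\bf Questions:}
\begin{enumerate}
\item Does theorem 2 hold for every $n\geq2$?
\item Let $H$ be an inner form of one of our groups, with $n$ large, and let $\pi_1,\pi_2,\pi_3$ be tempered cuspidal representations, not assumed generic. Is the period nonzero as soon as there is an invariant trilinear form at every place?
\end{enumerate}

\end{document}
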